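\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\kt}[1]{$K3^{[#1]}$-type}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Voisin Maps for Manifolds of $K3^{[n]}$-type}
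\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14J42; secondary: 14E05, 14F08, 14D20}
\keywords{irreducible symplectic manifolds, dominant rational maps, stable objects, Lang's conjecture}

\begin{abstract}
Voisin constructed a rational map of degree six from the square of the variety of lines on a cubic fourfold onto the Lehn--Lehn--Sorger--van Straten eightfold. We show that such maps exist in all higher dimensions. More precisely, we give a lattice-theoretic criterion for a manifold of \kt{a+b} to be dominated, with degree $\binom{a+b}{a}$, by the product of a manifold of \kt{a} and a manifold of \kt{b}. For all $a,b\geq 2$ the criterion holds on a locally complete family of polarised manifolds. As an application, we prove Lang's conjecture on coverings by abelian varieties for the very general members of infinitely many locally complete families, of unbounded dimension.
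\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with dominant rational maps from products onto irreducible symplectic manifolds. The basic example comes from a $K3$ surface $S$: taking the union of two disjoint subschemes defines a map $S^{[a]}\times S^{[b]}\dashrightarrow S^{[a+b]}$ of degree $\binom{a+b}{a}$. Hilbert schemes of projective $K3$ surfaces depend on $19$ parameters, whereas polarised manifolds of \kt{n} depend on $20$. The very general member of such a locally complete family has Picard rank one and is not a moduli space of sheaves on any $K3$ surface. By a theorem of Amerik and Campana \cite{AC08}, the general fibres of its rational fibrations are of general type.

It is therefore surprising that such a manifold can be dominated by a product of irreducible symplectic manifolds. Let $F$ be the variety of lines on a general cubic fourfold \cite{BD85}, and let $Z$ be the eightfold of Lehn, Lehn, Sorger and van Straten \cite{LLSvS17}. Voisin \cite{Voi16} constructed a rational map $F\times F\dashrightarrow Z$ of degree six from the geometry of cubic surfaces. Chen \cite{Che21} described it in terms of extensions of objects in the Kuznetsov component of the cubic. As far as we know, no other locally complete family of \kt{n} was known to have this property.

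The question addressed here is whether Voisin's map is an isolated phenomenon. We show that it has analogues for every pair of dimensions, in families which in general have no relation to cubic fourfolds. Recall that the second cohomology of a manifold $X$ of \kt{n} is, in a natural way, the orthogonal complement of a vector $v$ of square $2n-2$ in the Mukai lattice. Our main result is the following:

\begin{thm*}
Let $X$ be a manifold of \kt{n}. Assume that $v=v_1+v_2$, where $v_1$ and $v_2$ are integral classes of type $(1,1)$ with
\[(v_1,v_2)=1,\qquad v_1^2=2a-2>0,\qquad v_2^2=2b-2>0.\]
Then $a+b=n$, and there exist projective manifolds $X_1$ of \kt{a} and $X_2$ of \kt{b} and a dominant rational map $X_1\times X_2\dashrightarrow X$ of degree $\binom{n}{a}$.
\end{thm*}

A more precise statement is given in Theorem~\ref{thm:main}. The hypothesis only requires a lattice of rank two containing $v$ to be algebraic, so it can hold in Picard rank one:

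\begin{cor*}
For every $n\geq4$ there are at least $\lfloor n/2\rfloor-1$ locally complete families of polarised manifolds of \kt{n} all of whose members are dominated by a product of two irreducible symplectic manifolds.
\end{cor*}

See Corollary~\ref{cor:families}. The eightfolds $Z$ form the family with $a=b=2$.

Our main application concerns a conjecture of Lang \cite{Lan86}. It predicts that in a smooth projective variety which is not of general type, the images of non-constant rational maps from abelian varieties are Zariski dense. This is known for $K3$ surfaces \cite{MM83}, hence for their Hilbert schemes, and it is clear for manifolds with a lagrangian fibration. Among locally complete families of \kt{n} with $n\geq 2$, it holds for $F$ (see \cite{AV08}) and hence for $Z$. We are not aware of such a family of dimension greater than eight for which it was known. We obtain:

\begin{thm*}
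Let $m\geq1$ with $m\not\equiv2\pmod 3$, and let $n=3m^2-3m+4$. There is a locally complete family of polarised manifolds of \kt{n} whose very general member is swept out by generically finite rational images of abelian surfaces.
\end{thm*}

See Theorem~\ref{thm:lang}. We do not prove Lang's conjecture for all manifolds of \kt{n}, and we do not claim that our criterion is necessary.

The proof of the main theorem has two parts. We first treat moduli spaces of stable objects on a $K3$ surface, where the map sends two objects to their unique non-split extension, as in Chen's description of Voisin's map. We bound the degree of its graph in terms of $a$ and $b$ alone. We then use the lattice-theoretic characterisation of moduli spaces, due to Mongardi and Wandel \cite{MW15} and to Addington \cite{Add16}, to see that these manifolds are dense in the relevant deformation space. The uniform bound allows us to pass to all deformations.

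The paper is organised as follows. Section~\ref{sec:prel} collects what we need on lattices, on the Torelli theorem and on stable objects. In Section~\ref{sec:ext} we construct the map for moduli spaces and prove the bound. Section~\ref{sec:def} contains the deformation argument, and Section~\ref{sec:appl} the applications.

We work over the complex numbers.

\section{Preliminaries}\label{sec:prel}

\subsection{Lattice theory}
Let $\Lambda$ be the Mukai lattice, that is, the even unimodular lattice of signature $(4,20)$.

\begin{defn}
Let $v\in\Lambda$ be primitive and let $a,b\geq2$. A \emph{splitting of type $(a,b)$} of $v$ is a decomposition $v=v_1+v_2$ in $\Lambda$ with $(v_1,v_2)=1$, $v_1^2=2a-2$ and $v_2^2=2b-2$.
\end{defn}

Given a splitting, we put $n=a+b$, so that $v^2=2n-2$. The vectors $v_1$ and $v_2$ are primitive. They span a positive definite lattice $N$ of discriminant $\Delta=v_1^2v_2^2-1$. We do not assume that $N$ is primitive in $\Lambda$. For $w\in N$ we set
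\[Jw=(w,v_1)v_2-(w,v_2)v_1.\]
The form $(Jw,u)$ is alternating on $N$. A direct computation gives $(Jv_1,v_2)=\Delta$, $(Jw)^2=\Delta w^2$ and
\begin{equation}\label{eq:J}
Jv=(2b-1)Jv_1-\Delta v_2=(2a-1)Jv_2+\Delta v_1 .
\end{equation}

\begin{lem}\label{lem:cone}
Let $u_1,\dots,u_r\in\Lambda$ be non-zero vectors in the cone $\Q_{\geq0}v_1+\Q_{\geq0}v_2$ such that
\[\sum_j u_j=v\qquad\text{and}\qquad\sum_j(u_j^2+2)\geq v^2+2.\]
Then either $r=1$, or $r=2$ and $\{u_1,u_2\}=\{v_1,v_2\}$.
\end{lem}

\begin{proof}
The inequality is equivalent to $\sum_{i<j}(u_i,u_j)\leq r-1$. All entries of the Gram matrix of $v_1,v_2$ are positive, so every $(u_i,u_j)$ is a positive integer. Hence $r\leq2$, and $(u_1,u_2)=1$ if $r=2$.

In this case write $u_1=xv_1+yv_2$ with $0\leq x,y\leq1$. Put $x'=\min(x,1-x)$ and $y'=\min(y,1-y)$. Then
\[1=x(1-x)v_1^2+y(1-y)v_2^2+x(1-y)+y(1-x)\geq x'^2v_1^2+y'^2v_2^2+2x'y'.\]
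Subtracting one of $0,v_1,v_2,v$ from $u_1$, we obtain a vector $\pm x'v_1\pm y'v_2$ of $\Lambda$, and its square is at most $1$. As $\Lambda$ is even and $N$ is positive definite, this vector is zero. Thus $x,y\in\{0,1\}$.
\end{proof}

\subsection{Manifolds of \kt{n} and the Torelli theorem}
Let $X$ be a manifold of \kt{n} with $n\geq 2$, and let $\sigma$ be a symplectic form on it. We endow $H^2(X,\Z)$ with the Beauville--Bogomolov form. The Fujiki relation $\int_X\alpha^{2n}=\frac{(2n)!}{2^nn!}(\alpha,\alpha)^n$, applied to $\sigma+\bar\sigma$, gives
\begin{equation}\label{eq:fujiki}
\int_X\sigma^n\bar\sigma^n=n!\,(\sigma,\bar\sigma)^n .
\end{equation}
We use the local Torelli theorem and two results of Huybrechts \cite{Huy99}. The period map is surjective on each connected component of the moduli space of marked manifolds, and $X$ is projective if it has an integral $(1,1)$-class of positive square. We also need the global Torelli theorem in the following form.

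\begin{thm}[{Markman, Verbitsky; see \cite[Thm.~1.3, Cor.~9.5, Thm.~9.8]{Mar11}}]\label{thm:torelli}
There is a natural $O(\Lambda)$-orbit of primitive embeddings $\iota\colon H^2(X,\Z)\to\Lambda$, and it is invariant under parallel transport. Let $X'$ be another manifold of \kt{n}. A Hodge isometry $H^2(X,\Z)\to H^2(X',\Z)$ which identifies the two orbits and maps an ample class to an ample class is induced by an isomorphism.
\end{thm}

We call the members of this orbit \emph{natural embeddings}. If $\iota$ is natural, then so is $-\iota$. A natural embedding defines a Hodge structure of weight two on $\Lambda$ with $\Lambda^{2,0}=\iota(H^{2,0}(X))$, for which the orthogonal complement of the image is of type $(1,1)$.

\begin{defn}
Fix a Hodge structure on $\Lambda$ given by a class $\omega\in\Lambda_\C$ with $\omega^2=0$ and $(\omega,\bar\omega)>0$. Let $w\in\Lambda$ be primitive and of type $(1,1)$, with $w^2=2k-2>0$. A \emph{model of $w$} is a manifold of \kt{k} together with a natural embedding which has image $w^\perp$ and induces the given Hodge structure.
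\end{defn}

Models always exist. Indeed, $O(\Lambda)$ is transitive on primitive vectors of a given square, so a Hilbert scheme of $k$ points has a natural embedding with image $w^\perp$. We regard this embedding as a marking and apply the surjectivity of the period map.

\subsection{Moduli spaces of stable objects}\label{ssec:stab}
Let $S$ be a projective $K3$ surface with symplectic form $\sigma_S$. We consider $H^*(S,\Z)\cong\Lambda$ with its Mukai pairing and its Hodge structure of weight two, and we call integral $(1,1)$-classes \emph{algebraic}. For $E,F\in D^b(S)$ we have $\chi(E,F)=-(v(E),v(F))$.

Let $P$ be a positive definite plane in the real span of the algebraic classes, which is not orthogonal to any algebraic class of square $-2$. By \cite[Thm.~1.1]{Bri08} there is a stability condition $\tau=(Z,\mc{P})$ in Bridgeland's distinguished component with $Z=(e_1+ie_2,-)$ for a suitable basis $e_1,e_2$ of $P$. A $\tau$-stable object $F$ satisfies $\dim\Ext^1(F,F)=v(F)^2+2$. Stability is an open condition in families \cite{Tod08,BM14a}.

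By a \emph{family} over a smooth variety $B$ we mean a perfect complex $\mc{F}$ on $S\times B$. If $B=C$ is a projective curve and the fibres have Mukai vector $w$, we define $u(\mc{F})\in H^*(S,\Q)$ by
\[\ch(\mc{F})\sqrt{\td_S}=w\otimes1+u(\mc{F})\otimes[\mathrm{pt}].\]
The derived pushforward of $\mc{F}$ to $S$ then has Mukai vector $u(\mc{F})+(1-g(C))w$.

\begin{thm}[{Bayer and Macr\`i \cite[Thms.~1.3, 4.1, 6.10]{BM14a}, \cite[Sect.~3]{BM14b}}]\label{thm:BM}
Let $w$ be primitive and algebraic with $w^2=2k-2>0$. Assume that all $\tau$-semistable objects with Mukai vector $w$ are stable. Then the following hold.
\begin{enumerate}
\item The moduli space $M_\tau(w)$ of these objects, with a fixed phase, is a projective manifold of \kt{k}.
\item The Mukai homomorphism $\theta_w\colon w^\perp\to H^2(M_\tau(w),\Z)$ is a Hodge isometry, and its inverse is a natural embedding. We choose its sign so that $\theta_w(x)\cdot C=(x,u(\mc{F}))$ for every family $\mc{F}$ of objects of $M_\tau(w)$ over a smooth projective curve $C$.
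\item There is an ample real divisor class $\ell$ with $\ell\cdot C=\im\big(-Z(u(\mc{F}))/Z(w)\big)$ for all such families.
\end{enumerate}
\end{thm}

A universal family exists \'etale locally on $M_\tau(w)$. Since the Brauer group of a smooth curve vanishes, every morphism from a smooth curve to $M_\tau(w)$ is given by a family.

Finally we recall Mukai's two-form; see \cite[Ch.~10]{HL10} and \cite{KM09}. Let $\mc{F}$ be a family over $B$. The class $\ch_2(\mc{F})\in H^2(\Omega^2_{S\times B})$ has a component in $H^2(\mc{O}_S)\otimes H^0(\Omega^2_B)$. Pairing it with $\sigma_S$ gives a two-form $\sigma_{\mc{F}}$ on $B$. After rescaling by a universal constant, it has the following properties:
\begin{itemize}
\item It is compatible with base change and additive in exact triangles.
\item At $p\in B$ it is the pullback of the Serre pairing under the Kodaira--Spencer map $T_pB\to\Ext^1(\mc{F}_p,\mc{F}_p)$. In particular, its rank is at most $\dim\Ext^1(\mc{F}_p,\mc{F}_p)$.
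\item If $\mc{F}$ defines a morphism $B\to M_\tau(w)$, then $\sigma_{\mc{F}}$ is the pullback of the symplectic form $\theta_w(\sigma_S)$.
\end{itemize}

\section{Extensions of Stable Objects}\label{sec:ext}

In this section we construct the map for moduli spaces on a projective $K3$ surface $S$. It will be enough to do so when the algebraic classes orthogonal to $N$ are very negative.

\begin{defn}
A splitting $v=v_1+v_2$ in $H^*(S,\Z)$ is \emph{isolated} if $v_1$ and $v_2$ are algebraic and every non-zero algebraic class orthogonal to $N$ has square less than $-\Delta^2(v^2+2)$.
\end{defn}

\begin{prop}\label{prop:K3}
Let $v=v_1+v_2$ be an isolated splitting of type $(a,b)$. There are a stability condition $\tau$ and a sign $\varepsilon$ with the following properties.
\begin{enumerate}
\item Theorem~\ref{thm:BM} applies to $M_1=M_\tau(v_1)$, $M_2=M_\tau(v_2)$ and $M=M_\tau(v)$. The classes $H_i=\varepsilon\theta_{v_i}(Jv_i)$ and $H=\varepsilon\theta_v(Jv)$ are ample.
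\item There is a rational map $\varphi\colon M_1\times M_2\dashrightarrow M$ with $\varphi^*\theta_v(\sigma_S)=\theta_{v_1}(\sigma_S)+\theta_{v_2}(\sigma_S)$.
\item Let $L=(2b-1)H_1+(2a-1)H_2$. The closure $\Gamma$ of the graph of $\varphi$ satisfies
\[(L+H)^{2n}\cdot\Gamma\leq4^n\int_{M_1\times M_2}L^{2n}.\]
\end{enumerate}
\end{prop}

By the Fujiki relation, the bound in (3) depends only on $a$ and $b$. The proof occupies the rest of this section.

No algebraic class of square $-2$ is orthogonal to $N$. We may therefore choose $\tau=(Z,\mc{P})$ as in Subsection~\ref{ssec:stab}, with $P=N_\R$. The central charge vanishes on $N^\perp$ and maps $N_\R$ isomorphically onto $\C$. Choose phases $\phi_i$ of $Z(v_i)$ with $0<|\phi_1-\phi_2|<1$. Exchanging $v_1$ and $v_2$ replaces $J$ by $-J$. Hence we may assume $\phi_1>\phi_2$, and we prove the proposition with $\varepsilon=1$. Let $\phi\in(\phi_2,\phi_1)$ be the phase of $Z(v)$. The objects of $M_1$, $M_2$ and $M$ are taken with phases $\phi_1$, $\phi_2$ and $\phi$.

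There is a constant $c>0$ such that
\begin{equation}\label{eq:Z}
\im\big(Z(w)\overline{Z(u)}\big)=c\,(Jw,u)\qquad\text{for all }w\in N,\ u\in H^*(S,\Q).
\end{equation}
Indeed, both sides vanish for $u\in N^\perp$, both are alternating on $N$, and both are positive for $w=v_1$ and $u=v_2$.

\begin{lem}\label{lem:inN}
Let $u$ be the Mukai vector of a $\tau$-stable object. Assume that its orthogonal projection to $N_\Q$ is $u'=xv_1+yv_2$ with $0\leq x,y\leq1$. Then $u=u'$.
\end{lem}

\begin{proof}
We have $u^2\geq-2$, $u'^2\leq v^2$ and $\Delta u'\in N$. So $\Delta(u-u')$ is an algebraic class orthogonal to $N$, of square at least $-\Delta^2(v^2+2)$. It vanishes because the splitting is isolated.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K3}(1)]
Let $w\in\{v_1,v_2,v\}$. By Lemma~\ref{lem:inN}, a Jordan--H\"older factor of a strictly semistable object with Mukai vector $w$ would have Mukai vector $xw$ with $0<x<1$. This is impossible, since $w$ is primitive. So Theorem~\ref{thm:BM} applies. By \eqref{eq:Z}, the ample class $\ell$ on $M_\tau(w)$ is a positive multiple of $\theta_w(Jw)$.
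\end{proof}

Let $E_i\in M_i$. The inequalities $\phi_2<\phi_1<\phi_2+1$ and Serre duality show that $\Ext^j(E_1,E_2)=0$ for $j\neq1,2$. Therefore
\begin{equation}\label{eq:ext}
\dim\Ext^1(E_1,E_2)-\dim\Ext^2(E_1,E_2)=(v_1,v_2)=1,
\end{equation}
and non-split extensions of $E_1$ by $E_2$ always exist. We prove their stability by comparing ranks of two-forms, in the spirit of Mumford's argument on zero-cycles \cite{Mum68}.

\begin{lem}\label{lem:stable}
Let $(E_1,E_2)\in M_1\times M_2$ be very general. Then in every non-split triangle $E_2\to E\to E_1$ the object $E$ is $\tau$-stable.
\end{lem}

\begin{proof}
Refine the Harder--Narasimhan filtration of $E$ to a filtration with stable factors $F_1,\dots,F_r$ of non-increasing phases, and let $u_j=v(F_j)$. As $E\in\mc{P}[\phi_2,\phi_1]$, the projection of $u_j$ to $N_\Q$ is a non-zero vector $x_jv_1+y_jv_2$ with $x_j,y_j\geq0$. Moreover $\sum x_j=\sum y_j=1$. By Lemma~\ref{lem:inN} we have $u_j=x_jv_1+y_jv_2$.

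We now let this filtration vary. Choose an \'etale map $B_0\to M_1\times M_2$, with $B_0$ affine and irreducible, over which there are universal families $\mc{E}_1$ and $\mc{E}_2$. Let $k_0\subset\C$ be a countable algebraically closed field over which $S$ and these data are defined. Being very general, $(E_1,E_2)$ is the image of a point of $B_0$ that is generic over $k_0$. The object $E$ and its filtration involve finitely many objects and morphisms. They are therefore defined over a smooth finitely generated $k_0$-subalgebra of $\C$ containing the coordinates of this point.

Extending scalars to $\C$, we obtain a smooth variety $B$ dominating $B_0$ and families $\mc{F}_j$ over $B$ with
\[[\mc{F}_1]+\dots+[\mc{F}_r]=[\mc{E}_1]+[\mc{E}_2]\quad\text{in }K_0(S\times B).\]
Each $F_j$ is a fibre of $\mc{F}_j$, so by semicontinuity $\sigma_{\mc{F}_j}$ has generic rank at most $u_j^2+2$. On the other hand, $\sum\sigma_{\mc{F}_j}=\sigma_{\mc{E}_1}+\sigma_{\mc{E}_2}$ is the pullback of a symplectic form on $M_1\times M_2$. Its generic rank is $2a+2b=v^2+2$. Hence $\sum(u_j^2+2)\geq v^2+2$.

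Suppose that $r>1$. By Lemma~\ref{lem:cone} and the ordering of the phases, $r=2$ and $u_1=v_1$. Since $\Hom(F_1,E_2)=0$, the composition $F_1\to E\to E_1$ is non-zero. It is a morphism between stable objects of the same phase, hence an isomorphism. So the triangle splits, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K3}(2)]
Let $e\geq1$ be the generic dimension of $\Ext^1(E_1,E_2)$. Over a dense open subset of $M_1\times M_2$, the spaces $\PP(\Ext^1(E_1,E_2))$ form an \'etale locally trivial $\PP^{e-1}$-bundle $W$. By Lemma~\ref{lem:stable} and the openness of stability, the extensions define a rational map $W\dashrightarrow M$, which is regular along very general fibres. By additivity, it pulls $\theta_v(\sigma_S)$ back to $\theta_{v_1}(\sigma_S)+\theta_{v_2}(\sigma_S)$. This form has rank $2n=\dim M$, so the map is dominant.

Suppose that $e\geq2$. A line in a very general fibre carries a family $\mc{E}$ which is an extension of $E_1\boxtimes\mc{O}(-1)$ by $E_2\boxtimes\mc{O}$. Thus $u(\mc{E})=-v_1$, and $H$ has degree $-(Jv,v_1)=\Delta>0$ on the line. It follows that $M$ is uniruled, which is absurd. Hence $e=1$, and we have constructed $\varphi$.
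\end{proof}

\begin{lem}\label{lem:curve}
Let $C\subset M_1\times M_2$ be a smooth projective curve. Assume that at a general point of $C$ we have $\dim\Ext^1(E_1,E_2)=1$ and the non-split extension is stable. Let $\psi\colon C\to M$ be the morphism induced by $\varphi$. Then $\deg\psi^*H\leq L\cdot C$.
\end{lem}

\begin{proof}
Let $\mc{E}_i$ be families over $C$ defining the maps $C\to M_i$, and put $u_i=u(\mc{E}_i)$. The derived pushforward $R$ of $R\mc{H}om(\mc{E}_1,\mc{E}_2)$ to $C$ is represented by a complex of vector bundles in degrees $1$ and $2$. By \eqref{eq:ext}, $\mc{H}^1(R)$ is a line bundle and $\mc{H}^2(R)$ is a torsion sheaf. Twisting $\mc{E}_1$ by a line bundle on $C$, we may assume that $\mc{H}^1(R)=\mc{O}_C$. Grothendieck--Riemann--Roch then gives
\[(u_1,v_2)-(v_1,u_2)=\deg R=\operatorname{length}\mc{H}^2(R)\geq0 .\]
The section $1$ of $\mc{H}^1(R)$ defines a triangle $\mc{E}_2\to\mc{E}\to\mc{E}_1$ whose general fibre is non-split. Using \eqref{eq:J}, we find
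\begin{equation}\label{eq:deg}
(Jv,u(\mc{E}))=(Jv,u_1)+(Jv,u_2)=L\cdot C-\Delta\deg R\leq L\cdot C .
\end{equation}

Finitely many fibres of $\mc{E}$ may be unstable, so we compare $\mc{E}$ with a family $\mc{E}'$ defining $\psi$. The general fibres of the two families are isomorphic stable objects. After twisting $\mc{E}'$ by a sufficiently ample line bundle on $C$, there is thus a morphism $\mc{E}\to\mc{E}'$ whose cone $Q$ is supported over finitely many points of $C$. Let $G\in D^b(S)$ be the pushforward of $Q$, so that $u(\mc{E}')=u(\mc{E})+v(G)$.

Choose an effective divisor $D$ on $C$ so large that $Q(-D)\to Q$ is zero. Then $Q\otimes^{\mathbf{L}}\mc{O}_D\cong Q\oplus Q[1]$. Restricting to $D$ and pushing forward to $S$, we get a triangle
\[A\to A'\to G\oplus G[1],\]
where $A$ is an iterated extension of fibres of $\mc{E}$ and $A'$ is an iterated extension of fibres of $\mc{E}'$. Thus $A\in\mc{P}[\phi_2,\phi_1]$ and $A'\in\mc{P}(\phi)$. It follows that $G\oplus G[1]\in\mc{P}[\phi,\phi_1+1]$, and therefore $G\in\mc{P}[\phi,\phi_1]$. By \eqref{eq:Z} we have $(Jv,v(G))\leq0$. Hence
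\[\deg\psi^*H=(Jv,u(\mc{E}'))\leq(Jv,u(\mc{E})),\]
and we conclude by \eqref{eq:deg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K3}(3)]
Put $s_j=L^{2n-j}H^j\cdot\Gamma$. These numbers are positive, as $L$ and $H$ are big and nef on $\Gamma$. A general complete intersection curve for a very ample multiple of $L$ avoids the indeterminacy locus of $\varphi$. Applying Lemma~\ref{lem:curve} to it gives $s_1\leq s_0$. By the Khovanskii--Teissier inequalities, the ratios $s_j/s_{j-1}$ are non-increasing. So $s_j\leq s_0$ for all $j$, and $\sum_j\binom{2n}{j}s_j\leq4^ns_0$.
\end{proof}

\section{Numerically Decomposable Manifolds}\label{sec:def}

We now turn to manifolds which need not be moduli spaces.

\begin{defn}
Let $X$ be a manifold of \kt{n} with a natural embedding $\iota$, and let $v$ generate the orthogonal complement of the image of $\iota$. We call $X$ \emph{numerically decomposable of type $(a,b)$} if $v$ has a splitting $v=v_1+v_2$ of type $(a,b)$ in which $v_1$ and $v_2$ are of Hodge type $(1,1)$.
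\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be numerically decomposable of type $(a,b)$, and let $X_1$ and $X_2$ be any models of $v_1$ and $v_2$. Let $\sigma$, $\sigma_1$ and $\sigma_2$ be the symplectic forms corresponding to a generator of $\Lambda^{2,0}$. Then the three manifolds are projective, and there is a dominant rational map
\[\varphi\colon X_1\times X_2\dashrightarrow X\qquad\text{with}\qquad\varphi^*\sigma=\sigma_1+\sigma_2 ,\]
up to the signs of $\sigma_1$ and $\sigma_2$. Its degree is $\binom{a+b}{a}$.
\end{thm}

\begin{proof}
\emph{Step 1: the families.} The vectors $Jv_1$, $Jv_2$ and $Jv$ define integral $(1,1)$-classes $H_1$, $H_2$ and $H$ of positive square on $X_1$, $X_2$ and $X$. So these manifolds are projective. Changing the signs of the natural embeddings if necessary, we may assume that the three classes lie in the positive cones. With this normalisation we will obtain $\varphi^*\sigma=\sigma_1+\sigma_2$.

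The lattice $N^\perp$ has signature $(2,20)$. Consider its period domain
\[\Omega_N=\{[\omega]\in\PP(N^\perp_\C)\mid\omega^2=0,\ (\omega,\bar\omega)>0\},\]
and let $0\in\Omega_N$ be the period of $X$. By the local Torelli theorem, over a small ball $U\subset\Omega_N$ around $0$ there are smooth families $\mc{X}_1$, $\mc{X}_2$ and $\mc{X}$ deforming $X_1$, $X_2$ and $X$. Their fibres over $t$ are models of $v_1$, $v_2$ and $v$ for the Hodge structure defined by $t$. The classes $H_1$, $H_2$ and $H$ remain of type $(1,1)$, and they come from line bundles on the total spaces.

Let $U^\circ\subset U$ be the open subset over which all three classes are ample. Outside a countable union of hypersurfaces the fibres are projective of Picard rank one, and all these points lie in $U^\circ$. Hence $U^\circ$ is dense and connected. Put
\[\mc{Y}=\mc{X}_1\times_U\mc{X}_2\times_U\mc{X},\qquad L=(2b-1)H_1+(2a-1)H_2 .\]
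Over $U^\circ$ we measure degrees with respect to the relatively ample class $L+H$. Since $U$ is a ball, we can identify the homology groups of all fibres of $\mc{Y}$.

\emph{Step 2: a dense set of moduli spaces.} Call $t=[\omega]\in U^\circ$ \emph{special} if the following hold:
\begin{itemize}
\item The plane spanned by the real and imaginary parts of $\omega$ is defined over $\Q$.
\item No non-zero $x\in N^\perp$ with $x^2\geq-\Delta^2(v^2+2)$ is orthogonal to $\omega$.
\end{itemize}
The first condition holds on a dense set, and the second removes a locally finite union of hypersurfaces. So the special points are dense.

Let $t$ be special. The lattice of integral $(1,1)$-classes in $\Lambda$ has signature $(2,20)$, and its discriminant group has length at most two. By \cite[Cor.~1.13.5]{Nik80} it has a hyperbolic plane as a direct summand. We argue as in \cite[Prop.~2.3]{MW15} and \cite{Add16}. The orthogonal complement of this plane in $\Lambda$ is the $K3$ lattice, with a Hodge structure of Picard rank $20$. It is thus the second cohomology of a projective $K3$ surface $S$, and $\Lambda$ is Hodge isometric to $H^*(S,\Z)$.

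Under this isometry $v=v_1+v_2$ is an isolated splitting, so Proposition~\ref{prop:K3} applies. For $w\in\{v_1,v_2,v\}$, the map $\varepsilon\theta_w$ is a Hodge isometry from the second cohomology of our model of $w$ to that of $M_\tau(w)$. It respects natural embeddings and maps the ample class $Jw$ to an ample class. By Theorem~\ref{thm:torelli} it is induced by an isomorphism. We obtain a rational map
\[\varphi_t\colon\mc{X}_{1,t}\times\mc{X}_{2,t}\dashrightarrow\mc{X}_t\qquad\text{with}\qquad\varphi_t^*\omega=(\omega,\omega).\]
The degree of its graph $\Gamma_t\subset\mc{Y}_t$ is bounded independently of $t$.

\emph{Step 3: passing to the limit.} For $\gamma\in H_{4n}(\mc{Y}_0,\Z)$, let $U_\gamma\subset U^\circ$ be the set of points over which $\gamma$ is the class of an effective cycle. Locally over $U^\circ$, the effective $2n$-dimensional cycles of bounded degree in the fibres form a closed analytic subset of the product of the base with a projective Chow variety. The homology class is locally constant on this set. Consequently $U_\gamma$ is a closed analytic subset of $U^\circ$, and only finitely many effective classes of bounded degree occur over any compact subset of $U^\circ$.

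In particular, the classes $[\Gamma_t]$ take finitely many values as $t$ runs through the special points of a closed ball in $U^\circ$. By density, the corresponding sets $U_\gamma$ cover this ball. So one of them has non-empty interior. As $U^\circ$ is connected, there is a special point $t_0$ such that $\gamma=[\Gamma_{t_0}]$ satisfies $U_\gamma=U^\circ$.

We reach the central fibre by the usual argument for limits of graphs, as in \cite[Sect.~4]{Huy99}. Choose K\"ahler forms on the fibres near $\mc{Y}_0$ which depend continuously on $t$. Take points $t_j\in U^\circ$ converging to $0$, and effective cycles of class $\gamma$ over them. Their volumes are determined by $\gamma$ and the K\"ahler classes, so they are bounded. By Bishop's theorem \cite{Bis64}, a subsequence converges to an effective cycle $\Gamma_0$ of class $\gamma$ on $X_1\times X_2\times X$.

\emph{Step 4: the limit contains a dominant map.} The correspondence $\gamma$ defines a map $H^2(X,\C)\to H^2(X_1,\C)\oplus H^2(X_2,\C)$. Let $\alpha_1,\alpha_2\colon N^\perp_\C\to\Lambda_\C$ be the restrictions of its two components. Since $\gamma$ is algebraic over $U^\circ$, we have $\alpha_i(\omega)\in\C\omega$ for all $[\omega]\in U^\circ$. A non-empty open subset of $\Omega_N$ is not contained in a finite union of proper linear subspaces. Hence $\alpha_i$ preserves $N^\perp_\C$ and acts on it as a scalar. Evaluating at $t_0$ shows that this scalar is $1$. Therefore $\Gamma_0^*\sigma=\sigma_1+\sigma_2$.

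The class $\gamma$ has degree one over $X_1\times X_2$. So $\Gamma_0=\Gamma'+\Gamma''$, where $\Gamma'$ is the closure of the graph of a rational map $\varphi\colon X_1\times X_2\dashrightarrow X$ and no component of $\Gamma''$ dominates $X_1\times X_2$. The holomorphic two-form $\Gamma''^*\sigma$ vanishes on a dense open set, so it is zero. Thus $\varphi^*\sigma=\sigma_1+\sigma_2$. This form is symplectic, so $\varphi$ is dominant and generically finite.

Finally, \eqref{eq:fujiki} gives
\[\deg\varphi\cdot n!\,(\sigma,\bar\sigma)^n=\int_{X_1\times X_2}(\sigma_1+\sigma_2)^n(\bar\sigma_1+\bar\sigma_2)^n=\binom{n}{a}^2a!\,b!\,(\sigma,\bar\sigma)^n,\]
whence $\deg\varphi=\binom{n}{a}$.
\end{proof}

\begin{rmk}
The map $\varphi$ is never a morphism. Otherwise it would be \'etale, because it pulls back a symplectic form to a symplectic form. This is impossible, as $X$ is simply connected and $\deg\varphi>1$.
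\end{rmk}

\section{Applications}\label{sec:appl}

\subsection{Locally complete families dominated by products}
Every splitting $v=v_1+v_2$ in $\Lambda$ gives a locally complete family. Take a very general point of $\Omega_N$ and a model $X$ of $v$. Its Picard group is generated by an ample class $h$ proportional to $Jv$, so that $N_\Q$ is spanned by $v$ and $h$. Natural embeddings are invariant under parallel transport. Hence every member of the connected component of $(X,h)$ in the moduli space of polarised manifolds is numerically decomposable. This component has dimension $20$, and we call it a \emph{family associated with the splitting}.

\begin{cor}\label{cor:families}
Let $a,b\geq2$ and $n=a+b$. There is a locally complete family of manifolds of \kt{n}, with a primitive polarisation of square
\[\frac{(2n-2)\big(4(a-1)(b-1)-1\big)}{\gcd(2a-1,2b-1)^2},\]
each member of which is dominated with degree $\binom na$ by the product of a manifold of \kt{a} and a manifold of \kt{b}. Different unordered pairs $\{a,b\}$ give different families.
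\end{cor}

\begin{proof}
Every even lattice of rank two embeds primitively in $\Lambda$. So there is a splitting of type $(a,b)$ for which $N$ is primitive, and we apply Theorem~\ref{thm:main} to an associated family. The square of the polarisation is computed from $Jv=(2a-1)v_2-(2b-1)v_1$ and $(Jv)^2=\Delta v^2$. The transcendental lattice of the very general member is $N^\perp$, of discriminant $\Delta=4(a-1)(b-1)-1$. Together with $n$, this determines $\{a,b\}$.
\end{proof}

\begin{ex}
The table lists the first cases. Here $h_1$, $h_2$ and $h$ are the ample generators of the Picard groups of very general $X_1$, $X_2$ and $X$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|c|c|c|}
\hline
(a,b)&\dim X&h_1^2&h_2^2&h^2&\deg\varphi\\
\hline
(2,2)&8&6&6&2&6\\
(2,3)&10&14&28&56&10\\
(2,4)&12&22&66&110&15\\
(3,3)&12&60&60&6&20\\
(2,5)&14&30&120&20&21\\
\hline
\end{array}
\]
The first row has the source, the target and the degree of Voisin's map. In the third row $h_1$ has divisibility two, so $X_1$ is a Debarre--Voisin fourfold \cite{DV10}.
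\end{ex}

One can also prescribe one of the two factors.

\begin{cor}
Let $X_1$ be a projective manifold of \kt{a}, regarded as a model of a vector $v_1$. Assume that $(v_1,w)=1$ for some integral $(1,1)$-class $w\in\Lambda$. Then for infinitely many $b$ there is a dominant rational map $X_1\times X_2\dashrightarrow X$, where $X_2$ is of \kt{b}, $X$ is of \kt{a+b}, and both have the same Picard rank as $X_1$. This applies to every manifold of \kt{2} with a primitive polarisation of divisibility two.
\end{cor}

\begin{proof}
Let $h$ be a primitive ample class on $X_1$ and put $v_2=w+kh$. Then $(v_1,v_2)=1$, and $v_2^2$ tends to infinity with $k$. A prime $p$ dividing $v=v_1+v_2$ divides $(v,v_1)=2a-1$. As $h$ is primitive, $p$ divides $v$ for at most one residue of $k$ modulo $p$. So $v$ is primitive for infinitely many $k>0$, and we apply Theorem~\ref{thm:main} to a model of $v$. For the last assertion take $w=(v_1+h)/2$, where $h$ is the given polarisation.
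\end{proof}

\subsection{Coverings by abelian surfaces}
We now use splittings for which $N$ is not primitive. We need the following facts about the variety of lines $F$ of a general cubic fourfold.
\begin{itemize}
\item The moduli space of manifolds of \kt{2} with a polarisation of square $6$ and divisibility $2$ is irreducible, and its general member is such a variety $F$; see \cite{BD85,DM19}.
\item $F$ is swept out by surfaces birational to abelian surfaces, namely the surfaces of lines of the hyperplane sections with three nodes; see \cite{AV08}.
\item There is a rational map $f\colon F\dashrightarrow F$ with $f^*\sigma_F=-2\sigma_F$; see \cite{Voi04,AV08}.
\end{itemize}

\begin{thm}\label{thm:lang}
Let $m\geq1$ with $m\not\equiv2\pmod3$, and let $n=3m^2-3m+4$. There is a locally complete family of polarised manifolds of \kt{n} whose very general member $X$ has the following properties.
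\begin{enumerate}
\item There is a dominant rational map $F\times X_2\dashrightarrow X$ of degree $\binom n2$, where $F$ is the variety of lines of a cubic fourfold and $X_2$ is of \kt{n-2}.
\item $X$ is swept out by generically finite rational images of abelian surfaces. In particular, Lang's conjecture holds for $X$.
\item There is an irreducible subvariety of $X\times X$, dominant and generically finite over both factors, on whose smooth locus $\mathrm{pr}_2^*\sigma^n=4\,\mathrm{pr}_1^*\sigma^n$.
\end{enumerate}
\end{thm}

\begin{proof}
Embed the root lattice $A_2$ primitively in $\Lambda$, with basis $\lambda_1,\lambda_2$ satisfying $\lambda_i^2=2$ and $(\lambda_1,\lambda_2)=-1$. Put
\[v_1=\lambda_1,\qquad v_2=m\lambda_1+(2m-1)\lambda_2,\qquad v=(m+1)\lambda_1+(2m-1)\lambda_2 .\]
Then $(v_1,v_2)=1$ and $v_2^2=2(3m^2-3m+1)$. The vector $v$ is primitive, because $\gcd(m+1,2m-1)=\gcd(m+1,3)=1$. So we have a splitting of type $(2,n-2)$, and $N$ has index $2m-1$ in $A_2$.

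Let $X$ be very general in an associated family, and let $X_1$ be a model of $v_1$. The Picard group of $X_1$ is generated by $\lambda_1+2\lambda_2$. This class has square $6$ and divisibility $2$ in $\lambda_1^\perp$, and the period of $X_1$ is very general in the period domain of $A_2^\perp$. Hence $X_1$ is the variety of lines $F$ of a very general cubic fourfold. Theorem~\ref{thm:main} gives the map $\varphi$ in (1).

A general point of $X$ is the image of a general point $(x,y)\in F\times X_2$, at which $\varphi$ is defined and \'etale. Through $x$ there passes a surface $\Sigma$ birational to an abelian surface. The restriction of $\varphi$ to $\Sigma\times\{y\}$ is generically finite onto its image. This proves (2).

For (3), take the closure of the image of $\big(\varphi,\varphi\circ(f\times\mathrm{id})\big)$. The form $\varphi^*\sigma^n$ is a non-zero multiple of $\sigma_F^2\wedge\sigma_2^{n-2}$, so $f\times\mathrm{id}$ multiplies it by $4$.
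\end{proof}

\begin{rmk}
The first dimensions in Theorem~\ref{thm:lang} are $2n=8,44,80,188,260$. Families with these invariants were constructed in \cite{BLMNPS21} as moduli spaces of stable objects in Kuznetsov components of cubic fourfolds. The correspondences in (3) are volume-dilating self-$K$-correspondences in the sense of \cite{Voi04}.
\end{rmk}

\end{document}
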